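\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ub}{\bar u}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}
\title{\Large Stability and instability of strong rarefaction waves\\ for general hyperbolic-parabolic systems of conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\small
\textbf{Abstract:} We consider an $n\times n$ system of viscous conservation laws with possibly degenerate viscosity, and a Riemann solution made of any number of rarefaction waves of any strength. We attach to it an eigenvalue problem for an ordinary differential system which does not involve the viscosity. If no eigenvalue has real part at least $\frac12$, the Riemann solution is nonlinearly asymptotically stable. If some eigenvalue has real part greater than $\frac12$, it is nonlinearly unstable. As a consequence, rarefaction waves of the first and last families, and their superposition, are stable at every strength. For intermediate families this is false: we exhibit a symmetric $3\times3$ system with identity viscosity in which arbitrarily small perturbations of a rarefaction wave grow to a fixed size in the maximum norm. The proof of stability uses the monotonicity of each wave in its own characteristic field only, and controls the other fields by the spectral condition and a div-curl identity.

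\textbf{Key words}: Viscous conservation laws; strong rarefaction wave; composite wave; asymptotic stability; nonlinear instability.

\textbf{AMS(2020) Subject Classification}: 35B35, 35B40, 35L65, 76N10
\end{quote}

\section{Introduction}

This paper deals with the behavior for large time of solutions to the system
\begin{equation}\label{sys}
u_t+f(u)_x=(B(u)u_x)_x,\qquad x\in\R,\ t>t_0,
\end{equation}
subject to
\begin{equation}\label{data}
u(x,t_0)=u_0(x)\to u_\pm\quad\text{as }x\to\pm\infty .
\end{equation}
The unknown takes values in a convex open set $\mathcal O\subset\R^n$, on which $f$ and $B$ are smooth. We write $A=f'$ and make the usual structural assumptions of the Kawashima--Shizuta theory \cite{Ka,KS,SK}.
\begin{enumerate}
\item[(A1)] There is a smooth function $\eta$ on $\mathcal O$ such that $\eta''$ is positive definite, $\eta''A$ is symmetric, and $\eta''B$ is symmetric and nonnegative.
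\item[(A2)] For some $1\le r\le n$, the range of $B(u)$ is $\{0\}\times\R^r$ for all $u\in\mathcal O$.
\item[(A3)] On the range of the Riemann solution $U$ below, $A$ has simple eigenvalues $\lambda_1<\dots<\lambda_n$, and none of its eigenvectors lies in the kernel of $B$.
\end{enumerate}
We suppose that $u_-$ is joined to $u_+$ by a solution $\ub(x,t)=U(x/t)$ of $u_t+f(u)_x=0$ which consists of rarefaction waves. This means that there are a nonempty set $\K\subset\{1,\dots,n\}$ and disjoint nondegenerate compact intervals $I_k$, $k\in\K$, ordered from left to right by $k$, with the following properties. The function $U$ is continuous, is locally constant outside $I:=\bigcup_{k\in\K}I_k$, is smooth on each $I_k$, and
\begin{equation}\label{fan}
\lambda_k(U(y))=y,\qquad (A(U(y))-y)\,U'(y)=0\qquad\text{for }y\in I_k .
\end{equation}
We call $I_k$ the $k$-th fan. No restriction is placed on its size.

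For general systems, the stability of $\ub$ is known for weak waves. It was proved by Xin \cite{X88,X89} for $2\times2$ systems, and by Szepessy and Zumbrun \cite{SZ} for strictly parabolic $n\times n$ systems. Strong waves have been treated for particular classes of equations. After their work \cite{MN86} on weak waves, Matsumura and Nishihara \cite{MN92} settled the barotropic Navier--Stokes equations. Nishihara, Yang and Zhao \cite{NYZ} treated heat-conducting gases under a convexity hypothesis on the pressure as a function of volume and entropy. Yang and Zhao \cite{YZ} considered $2\times2$ systems with positive definite viscosity. Recently Liu and Li \cite{LL} proved the stability of one or two strong waves for a $2\times2$ chemotaxis system with degenerate viscosity. Other recent advances concern either gas dynamics \cite{DHLX,HKLO,WZ} or weak waves of general systems \cite{KMV}.

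The mechanism behind the results on strong waves is particularly transparent in \cite{LL}. The profile is monotone in $x$ and $t$, so the quadratic terms which it produces in the energy identity have a favorable sign, whatever their size. The derivative which the viscosity does not control is then recovered from the coupling of the equations. For a general system the quadratic term is $\ub_x\cdot\eta''f''(w,w)$, where $w$ is the perturbation. It has a sign only when $w$ points along the wave, and its coefficient decays like $1/t$, which is not integrable. To our knowledge it has remained open whether strong rarefaction waves of general viscous systems are always stable and, if not, which of them are. For strong shocks, by contrast, nonlinear stability has been reduced to a spectral condition \cite{MZ}.

The closest results on this question are inviscid. Lewicka \cite{Le1,Le2} gave sufficient conditions for $BV$ and $L^1$ stability near a strong rarefaction wave. Young \cite{Yo} and Jenssen \cite{Je} showed that, in $3\times3$ systems, waves of the outer families can be amplified without bound by repeated reflection from large waves of the middle family. We show that reflection of this kind inside the fans is the only obstruction to viscous stability, and that it can occur in the presence of a convex entropy.

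To state the results, regard $\lambda_j$ as a function of $y$ through $U(y)$, and put
\[
c_j(y):=\lambda_j(U(y))-y .
\]
For $j\notin\K$ the function $c_j$ has exactly one zero, and we let $I_j$ consist of that point. Choose continuous, piecewise smooth right and left eigenvectors $r_j(y)$, $l_j(y)$ of $A(U(y))$ with
\begin{equation}\label{norm}
l_j\cdot r_m=\delta_{jm},\qquad l_j'\cdot r_j=0,
\qquad\text{and set}\qquad \Omega_{jm}(y):=l_j'(y)\cdot r_m(y).
\end{equation}
The second condition is achieved by multiplying $l_j$ by $\exp(-\int l_j'\cdot r_j)$ and dividing $r_j$ by the same factor. A number $\mu$ with $\re\mu>0$ is called an \emph{eigenvalue of $U$} if there is a continuous, compactly supported $Y:\R\to\mathbb C^n$, $Y\not\equiv0$, such that each $Y_j$ is locally Lipschitz off $I_j$ and
\begin{equation}\label{eig}
Y_j'+\frac{\mu}{c_j}Y_j=\sum_{m}\Omega_{jm}Y_m\quad\text{on }\R\setminus I_j,\qquad Y_j=0\quad\text{on }I_j .
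\end{equation}
Eigenvalues give rise to solutions $t^{\mu-1}W(x/t)$ of the linearized inviscid system; see Section \ref{S4}. The spectral condition is
\begin{equation}\tag{S}
U\text{ has no eigenvalue with }\re\mu\ge\tfrac12 .
\end{equation}
We write $\|\cdot\|$ and $\|\cdot\|_1$ for the norms of $L^2(\R)$ and $H^1(\R)$, and measure the data by
\[
E_0:=\|u_0-U(\cdot/t_0)\|^2+\|u_0'\|_1^2+t_0^{-1/2}.
\]
Since \eqref{sys} is autonomous, $t_0>0$ only fixes the width of the initial profile. Taking it large plays the role of the small smoothing parameter in \cite{MN92,LL}, and it also separates the waves from each other.

\begin{theorem}\label{T1}
Assume {\rm(A1)--(A3)} and {\rm(S)}. There are $\delta_0,C_0>0$ such that, if $E_0\le\delta_0$, then \eqref{sys}--\eqref{data} has a unique global solution. It satisfies
\begin{equation}\label{est}
\sup_{t\ge t_0}\big(\|u-\ub\|^2+\|u_x\|_1^2\big)+\int_{t_0}^\infty\big(\|(u-\ub)_x\|^2+\|u_{xx}\|^2\big)dt\le C_0E_0
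\end{equation}
and
\begin{equation}\label{conv}
\lim_{t\to\infty}\ \sup_{x\in\R}|u(x,t)-U(x/t)|=0 .
\end{equation}
\end{theorem}

Condition (S) can often be checked without computation. Call $k$ \emph{intermediate} if $1<k<n$. Let $\Omega^k$ be the matrix $\Omega$ with its $k$-th row and column deleted, and let $\Theta_k:=\int_{I_k}|\Omega^k|\,dy$, where $|\cdot|$ is the Euclidean operator norm.

\begin{theorem}\label{T2}
Condition {\rm(S)} holds in each of the following cases:
\begin{enumerate}
\item[(1).] $\K\subset\{1,n\}$;
\item[(2).] $\K$ contains exactly one intermediate index $k$, and $\Theta_k<\pi/2$;
\item[(3).] the sum of $\Theta_k$ over the intermediate indices $k\in\K$ is less than $1$.
\end{enumerate}
In all three cases the waves of the families $1$ and $n$ may have any strength.
\end{theorem}

The next result shows that the threshold $\frac12$ is exact.

\begin{theorem}\label{T3}
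Assume {\rm(A1)--(A3)}, and let $U$ have an eigenvalue with $\re\mu>\frac12$. There is $\kappa>0$ with the following property. For all $\delta,R>0$ and all sufficiently large $t_0$, there is a smooth $u_0$ with $E_0\le\delta$ for which no global solution satisfies $\|u-\ub\|\le R$ and $\|u-\ub\|_{L^\infty}\le\kappa$ for all $t\ge t_0$.
\end{theorem}

Unstable waves do exist, and the instability can be seen in the maximum norm.

\begin{theorem}\label{T4}
There are a $3\times3$ system \eqref{sys} with $B=\Id$ and $A$ symmetric, a $2$-rarefaction wave $U$ along which the system is strictly hyperbolic with all fields genuinely nonlinear, and constants $\kappa,C>0$ such that the following holds. For every large $t_0$ there is a smooth $u_0$ with $E_0\le Ct_0^{-1/10}$ whose solution satisfies
\[
\|u(\cdot,t)-U(\cdot/t)\|_{L^\infty}>\kappa\qquad\text{at some time }t>t_0 .
\]
Moreover, the constant $\pi/2$ in Theorem \ref{T2} cannot be increased.
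\end{theorem}

\begin{remark}
Case (1) of Theorem \ref{T2} covers every $2\times2$ system satisfying {\rm(A1)--(A3)}. It also covers the Navier--Stokes--Fourier equations for any thermodynamically stable equation of state, without joint convexity of the pressure, and the fast rarefaction waves of viscous, resistive, heat-conducting planar magnetohydrodynamics in the strictly hyperbolic region.
\end{remark}

\begin{remark}
We do not decide the borderline case in which the largest real part of an eigenvalue equals $\frac12$. Also, our perturbations are small and have two derivatives. For special systems, several of the papers quoted above allow large or $H^1$ perturbations.
\end{remark}

The proof of Theorem \ref{T1} treats each characteristic field separately, and two of its ingredients have counterparts in \cite{LL}. Monotonicity is used only for the $k$-th component of the perturbation in the $k$-th fan, where it always gives the right sign. The recovery of the missing derivative, in the form of the compensating matrices of \cite{Ka,SK}, is used to remove the viscous coupling between different fields. Together with a quadratic version of Glimm's interaction functional \cite{Gl}, this gives one energy identity for each field, with an arbitrary weight in the manner of Goodman \cite{Go}. What remains is the linear coupling between different fields, which is neither small nor signed. The new step is to show that (S) controls the time integral of the flux across the rays $x=yt$. A quantitative form of the div-curl lemma of Murat and Tartar \cite{Ta} then shows that the coupling terms can be neglected.

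Section \ref{S2} studies the eigenvalue problem and proves Theorem \ref{T2}. Theorem \ref{T1} is proved in Section \ref{S3}, and Theorems \ref{T3} and \ref{T4} in Section \ref{S4}.

\section{Rarefaction waves}\label{S2}

Below, $C$ and $c$ are positive constants which may depend on the system, on $U$ and on auxiliary weights, but not on $t_0$, the time or the solution. A function of $y$ is always evaluated at $y=x/t$.

\subsection{The profile}

Fix $L$ such that all values of $\lambda_1,\dots,\lambda_n$ along $U$ lie in $(-L+1,L-1)$. For each $j$, let $J_j$ be the union of the intervals $[-L,\max I_k]$ with $k\in\K$, $k<j$, and of the intervals $[\min I_k,L]$ with $k\in\K$, $k>j$. Thus $J_j$ has at most two components, a left one and a right one.

\begin{lemma}\label{L21}
The profile has the following properties.
\begin{enumerate}
\item[(1).] $c_j$ is positive to the left of $I_j$, zero on $I_j$ and negative to the right of $I_j$. Moreover $|c_j|\ge c$ on $J_j$, and $I\subset I_j\cup J_j$.
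\item[(2).] $\Omega$ and $\lambda_j'=\frac{d}{dy}\lambda_j(U)$ are bounded and vanish outside $I$. For $k\in\K$ we have $\lambda_k'=1$ on $I_k$.
\item[(3).] $|\ub_x|+|\ub_t|\le Ct^{-1}\mathbf 1_I(x/t)$. If $P(y)$ is a Lipschitz matrix function and $\psi\in H^1$, then
\begin{equation}\label{BV}
\Big|\int\psi_x\cdot P\ub_x\,dx\Big|+\Big|\int\psi_x\cdot P\ub_t\,dx\Big|\le Ct^{-1}\|\psi\|_{L^\infty}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
On a fan $I_k$ the function $c_j=\lambda_j-\lambda_k$ has the sign of $j-k$, and outside $I$ we have $c_j'=-1$. This gives (1), while (2) follows from \eqref{fan} and \eqref{norm}. For (3), note that $\ub_x=t^{-1}U'(y)$ and $\ub_t=-t^{-1}yU'(y)$, and that $U'$ has compact support and bounded variation.
\end{proof}

\subsection{The eigenvalue problem}

Let $\Hs=\bigoplus_jL^2(J_j)$. Components of elements of $\Hs$ are extended by zero, so that $\Omega$ acts on $\Hs$ by multiplication followed by restriction. For $\re\mu\ge0$ define
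\[
(T_\mu g)_j(y)=\int_{\mp L}^y e_j(y,s)g_j(s)\,ds,\qquad e_j(y,s)=\exp\Big(-\mu\int_s^y\frac{dy'}{c_j(y')}\Big),
\]
with $-L$ on the left component of $J_j$ and $+L$ on the right one. By Lemma \ref{L21}-(1), $|e_j|\le1$ on the domain of integration. Hence $T_\mu$ is compact, uniformly bounded and analytic in $\mu$.

\begin{lemma}\label{L22}
A number $\mu$ with $\re\mu>0$ is an eigenvalue if and only if $\Id-T_\mu\Omega$ is not invertible on $\Hs$. Under {\rm(S)}, the operators $(\Id-T_\mu\Omega)^{-1}$ are uniformly bounded for $\re\mu\ge\frac12$.
\end{lemma}

\begin{proof}
The right side of \eqref{eig} involves $Y_m$ only on $I\setminus I_m\subset J_m$. Integrating \eqref{eig} from $\pm\infty$, we see that an eigenfunction restricts to a solution of $Y=T_\mu\Omega Y$ in $\Hs$, and is determined by this restriction. Conversely, a solution in $\Hs$ extends from $J_j$ to $\R\setminus I_j$ by the homogeneous equation, and by zero on a side where $J_j$ has no component. Next to $I_j$ it has the form
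\begin{equation}\label{edge}
Y_j=\text{const}\cdot|c_j|^\mu ,
\end{equation}
so it extends continuously by zero to $I_j$. The Fredholm alternative gives the first assertion.

Since $\Omega_{jj}=0$, the kernel of $T_\mu\Omega T_\mu$ has only off-diagonal entries. They have the form
\[
\pm\int e_j(y,s)\,\Omega_{jm}(s)\,e_m(s,s')\,ds,\qquad j\ne m,
\]
where the integral is over an interval contained in $J_j\cap J_m$. The product $e_je_m$ has modulus at most one, and its logarithmic derivative in $s$ is $\mu(c_j^{-1}-c_m^{-1})$. By strict hyperbolicity $|c_j^{-1}-c_m^{-1}|\ge c$. An integration by parts on each fan bounds the kernel by $C/|\mu|$. Therefore
\[
(\Id-T_\mu\Omega)^{-1}=(\Id+T_\mu\Omega)\big(\Id-(T_\mu\Omega)^2\big)^{-1}
\]
is uniformly bounded for large $|\mu|$. On the remaining compact set we use (S) and continuity.
\end{proof}

We shall need this bound in the time domain. Put $\D=\partial_\tau+\frac12$.

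\begin{lemma}\label{L23}
Assume {\rm(S)}. Let $\Phi_j\in H^1(J_j\times(\tau_0,\tau_1))$ vanish at $\tau=\tau_0$ and at $y=\pm L$, and suppose that
\begin{equation}\label{ibvp}
\partial_y\Phi_j+c_j^{-1}\D\Phi_j=\sum_m\Omega_{jm}\mathbf 1_{J_m}\Phi_m+g_j\qquad\text{on }J_j\times(\tau_0,\tau_1).
\end{equation}
Then $\|\Phi\|_{L^2(\tau_0,\tau_1;\Hs)}\le C\|g\|_{L^2(\tau_0,\tau_1;\Hs)}$, with $C$ independent of $\tau_0,\tau_1$.
\end{lemma}

\begin{proof}
We may take $\tau_0=0$. System \eqref{ibvp} consists of transport equations with speeds $c_j$ and bounded coupling. Their only inflow boundaries are $y=\pm L$, so the system generates a strongly continuous semigroup on $\Hs$. Extend $g$ by zero for $\tau>\tau_1$, and continue $\Phi$ as a solution. It grows at most exponentially, and for large $\re s$ the Laplace transforms satisfy
\[
\widehat\Phi(s)=(\Id-T_\mu\Omega)^{-1}T_\mu\,\widehat g(s),\qquad\mu=s+\tfrac12 .
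\]
By Lemma \ref{L22} the multiplier is analytic and bounded for $\re s>0$. The Paley--Wiener theorem gives the estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $Y$ be a compactly supported solution of \eqref{eig} with $\re\mu>0$. It suffices to show that $Y=0$ on $I$. If $1\in\K$, then on $(-\infty,\max I_1]$ the components $Y_2,\dots,Y_n$ solve a closed linear system and vanish near $-\infty$. Hence $Y=0$ on $I_1$. In the same way $Y=0$ on $I_n$ if $n\in\K$. This proves (1).

In case (2), let $Y_-=(Y_j)_{j<k}$ and $Y_+=(Y_j)_{j>k}$. By the previous paragraph, $Y_+$ vanishes at the left end of $I_k$ and $Y_-$ at the right end. If $Y\not\equiv0$ on $I_k$, then $Y$ has no zero there, and the angle $\vartheta=\arctan(|Y_+|/|Y_-|)$ runs from $0$ to $\pi/2$. The signs of the $c_j$ give $|Y_+|'\le|(\Omega^kY)_+|$ and $|Y_-|'\ge-|(\Omega^kY)_-|$ almost everywhere. Thus
\[
\vartheta'=\frac{|Y_-|\,|Y_+|'-|Y_+|\,|Y_-|'}{|Y|^2}\le|\Omega^k| ,
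\]
which contradicts $\Theta_k<\pi/2$.

In case (3), let $N^2=\sum_j\sup_I|Y_j|^2$. From $|e_j|\le1$ and Minkowski's inequality we get $N\le N\sum\Theta_k$, the sum being over the intermediate indices. Hence $N=0$.
\end{proof}

\section{Stability of strong rarefaction waves}\label{S3}

In this section we assume (A1)--(A3) and (S), and prove Theorem \ref{T1}. Set
\[
w=u-\ub,\qquad h=B(u)u_x,\qquad q=f(u)-f(\ub)-A(\ub)w .
\]
The Lipschitz function $\ub$ solves the inviscid system exactly, and we do not smooth it. Thus
\begin{equation}\label{weq}
w_t+(A(\ub)w)_x=(h-q)_x .
\end{equation}
By a solution on $[t_0,T]$ we mean a function $u$ with values in a compact subset of $\mathcal O$ such that $u-u_0\in C([t_0,T];H^2)$ and $h\in L^2(t_0,T;H^2)$. We use the standard local theory \cite{Ka,KS,Se}, with a fixed smooth background joining $u_-$ to $u_+$.

\begin{proposition}[Local existence]\label{P1}
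Let $u_0$ take values in a compact set $\mathcal N\subset\mathcal O$, with $u_0-u_\pm\in L^2(\R_\pm)$ and $\|u_0'\|_1\le1$. Then \eqref{sys}--\eqref{data} has a unique solution on a time interval whose length is bounded below in terms of $\mathcal N$.
\end{proposition}

\begin{proposition}[A priori estimate]\label{P2}
There are $\chi,C_0>0$ such that every solution on $[t_0,T]$ with
\begin{equation}\label{boot}
\sup_{t_0\le t\le T}\big(\|w\|+\|u_x\|_1\big)+t_0^{-1/4}\le\chi
\end{equation}
satisfies \eqref{est} with $[t_0,\infty)$ replaced by $[t_0,T]$.
\end{proposition}

Assume \eqref{boot}. Then $\|w\|_{L^\infty}+\|w_x\|_{L^\infty}+\|u_x\|_{L^\infty}\le C\chi$. For small $\chi$, the solution therefore stays in a compact set on which the conditions in (A3) hold. Introduce the characteristic components $z_j=l_j\cdot w$ and the finite quantity
\[
M:=\sup_{t_0\le t\le T}\|w\|^2+\int_{t_0}^T\|w_x\|^2dt+\sum_j\int_{t_0}^T\!\!\int_{I_j\cup J_j}z_j^2\,dy\,dt .
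\]
Here and below $dy=dx/t$. By Lemma \ref{L21}-(1), $\int_{t_0}^T\int_I|w|^2dy\,dt\le CM$.

We call a quantity $X$ \emph{negligible} if for every $\theta>0$ there are $\chi_\theta,C_\theta>0$, independent of $t_0$, $T$ and the solution, such that
\[
|X|\le\theta M+C_\theta E_0\qquad\text{whenever \eqref{boot} holds with }\chi\le\chi_\theta .
\]
If $X$ depends on a time $t\in[t_0,T]$, the bound must be uniform in $t$. Sums of negligible quantities are negligible. If $X$ is negligible, then so is $|X|^{1/2}(M+E_0)^{1/2}$. Our goal is to show that $M$ itself is negligible.

We shall use the following compensating matrix twice. Let $\pi_j$ be the spectral projections of $A$, and let $P$ be symmetric. Then
\begin{equation}\label{comp}
K:=\sum_{j\ne m}\frac{2\,\pi_j^TP\pi_m}{\lambda_m-\lambda_j}\quad\text{is skew, and}\quad
\xi\cdot KA\xi=\xi\cdot P\xi-\sum_j\pi_j\xi\cdot P\pi_j\xi .
\end{equation}
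Moreover, (A1) gives $|B\xi|^2\le C\,\xi\cdot\eta''B\xi$ and $l_j=\eta''r_j/(r_j\cdot\eta''r_j)$. Hence (A3) implies
\begin{equation}\label{beta}
r_j\cdot\eta''Br_j\ge c,\qquad \beta_j:=l_j\cdot Br_j\ge c .
\end{equation}

We begin with the derivatives, for which the profile need not be subtracted.

\begin{lemma}\label{L31}
For small $\chi$ there is a functional $\mathcal E(t)$, equivalent to $\|u_x\|_1^2$, with
\begin{equation}\label{high}
\mathcal E'+c\big(\|u_{xx}\|^2+\|h_{xx}\|^2\big)\le C\int|u_x|^3dx\le Ct^{-2}+C\chi\|w_x\|^2 .
\end{equation}
In particular, $\sup_t\|u_x\|_1^2+\int_{t_0}^T(\|u_{xx}\|^2+\|h_x\|^2)dt$ is negligible.
\end{lemma}

\begin{proof}
We compute for smooth solutions; the general case follows by mollification. In this proof $A$, $B$ and $S=\eta''$ are evaluated at $u$, and $\mathcal R$ is any term bounded by $C\int|u_x|^3+C\chi(\|u_{xx}\|^2+\|h_{xx}\|^2)$. We have
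\[
u_t=-Au_x+h_x,\qquad h_x=Bu_{xx}+O(|u_x|^2),\qquad u_{xt}=-Au_{xx}+h_{xx}+O(|u_x|^2).
\]
Since $SA$ is symmetric and $|u_x|^2|u_{xx}|\le|u_x|^3+C\chi|u_{xx}|^2$, integration by parts gives
\begin{equation}\label{h1}
\frac d{dt}\int u_x\cdot Su_x=-2\int u_{xx}\cdot SBu_{xx}+\mathcal R .
\end{equation}
Let $K(u)$ be given by \eqref{comp} with $P=SB$. Since $K$ is skew,
\begin{equation}\label{h2}
\frac d{dt}\int u_x\cdot Ku_{xx}=-2\int u_{xx}\cdot Ku_{xt}+\mathcal R
=2\int u_{xx}\cdot KAu_{xx}-2\int u_{xx}\cdot Kh_{xx}+\mathcal R .
\end{equation}
By \eqref{comp} and \eqref{beta}, the sum of \eqref{h1} and \eqref{h2} is at most $-c\|u_{xx}\|^2+C\|h_{xx}\|^2+\mathcal R$.

Next, $S_t=O(|u_x|+|h_x|)$ and $\|h_x\|_{L^\infty}\le C\chi+\|h_{xx}\|$, so $\int|S_t||u_{xx}|^2=\mathcal R$. Differentiating the equation twice, we obtain
\begin{equation}\label{h3}
\frac d{dt}\int u_{xx}\cdot Su_{xx}=-2\int Su_{xxx}\cdot h_{xx}+\mathcal R .
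\end{equation}
By (A2) we can write $h_{xx}=B\xi$ with $|\xi|\le C|h_{xx}|$. Also $Bu_{xxx}=h_{xx}-\varrho$, where $|\varrho|\le C(|u_x||u_{xx}|+|u_x|^3)$. The symmetry of $SB$ yields
\[
Su_{xxx}\cdot h_{xx}=\xi\cdot SBu_{xxx}=\xi\cdot SB\xi-\xi\cdot S\varrho\ge c|h_{xx}|^2-C|\varrho|^2 .
\]
So \eqref{h3} is at most $-c\|h_{xx}\|^2+\mathcal R$. The first inequality in \eqref{high} follows for
\[
\mathcal E=\int\big(u_x\cdot Su_x+u_x\cdot Ku_{xx}+\Lambda\,u_{xx}\cdot Su_{xx}\big)dx
\]
by taking $\Lambda$ large and then $\chi$ small. The second follows from $u_x=\ub_x+w_x$ and Lemma \ref{L21}-(3). Integration in time gives the last assertion.
\end{proof}

We turn to the characteristic components. Multiplying \eqref{weq} by $l_j$ gives
\[
\partial_tz_j+\partial_x(\lambda_jz_j)=\frac1t\sum_m\Omega_{jm}c_mz_m+l_j\cdot(h-q)_x ,
\]
and hence
\begin{equation}\label{zsq}
\partial_t(z_j^2)+\partial_x(\lambda_jz_j^2)+\frac{\lambda_j'}{t}z_j^2=\frac2t\sum_m\Omega_{jm}c_mz_jz_m+2z_j\,l_j\cdot(h-q)_x .
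\end{equation}
The errors produced by the last term will be measured by
\[
\rho(t):=t^{-1}\|w\|_{L^\infty}+t^{-2}+\chi\|w_x\|^2+\|w_x\|\sum_{j\ne m}\|z_jz_m\| .
\]
From $\|w\|_{L^\infty}^2\le C\|w\|\|w_x\|$ and \eqref{boot} we see that
\begin{equation}\label{errs}
\int\Big(|w||w_x|^2+|w|^3|w_x|+\frac{|w||w_x|+|w||\ub_x|+|w|^3}{t}+\frac{|w|^2}{t^2}\Big)dx\le C\rho .
\end{equation}

\begin{lemma}\label{L32}
At a fixed time, let $a$ be a bounded Lipschitz function of $x$. Then
\begin{multline*}
\Big|\int az_j\,l_j\cdot(h-q)_x\,dx+\int a\,(l_j\cdot w_x)\,(l_j\cdot B(\ub)w_x)\,dx\Big|\\
\le C\|a\|_{L^\infty}\,\rho+C\int|a_x||z_j|\big(|w_x|+|w|^2+t^{-1}|w|\big)dx ,
\end{multline*}
with $C$ independent of $a$.
\end{lemma}

\begin{proof}
The first integral equals $-\int(az_jl_j)_x\cdot(h-q)$, and
\begin{align*}
(az_jl_j)_x&=a_xz_jl_j+a(l_j\cdot w_x)l_j+O(|a||w|/t),\\
h&=B(\ub)\ub_x+B(\ub)w_x+O(|w||w_x|+|w|/t).
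\end{align*}
The contribution of $B(\ub)\ub_x$ is estimated by \eqref{BV} with $\psi=az_jl_j$. The rest of $h$ gives the second integral, up to errors covered by \eqref{errs} and by the term containing $a_x$.

Write $l_j\cdot q=\sum_{m,p}\gamma_{mp}(y)z_mz_p+O(|w|^3)$ with Lipschitz coefficients $\gamma_{mp}$. Note that $l_j\cdot w_x=\partial_xz_j+O(|w|/t)$. Up to errors of the same kind, it remains to bound the integrals $\int a\gamma_{mp}z_mz_p\,\partial_xz_j$. Those with $m\ne p$ are at most $C\|a\|_{L^\infty}\rho$. For the others we use
\[
z_m^2\,\partial_xz_j=\partial_x(z_m^2z_j)-2z_jz_m\,\partial_xz_m\quad(m\ne j),\qquad z_j^2\,\partial_xz_j=\tfrac13\partial_x(z_j^3).
\]
The term $z_jz_m\partial_xz_m$ again contains two different components. After an integration by parts, the exact derivatives contribute at most $C\int(|a_x|+|a|/t)|z_j||w|^2$.
\end{proof}

Products of different components are controlled by transversality.

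\begin{lemma}\label{L33}
The quantities $Q:=\sum_{j\ne m}\int_{t_0}^T\|z_jz_m\|^2dt$ and $\int_{t_0}^T\rho\,dt$ are negligible.
\end{lemma}

\begin{proof}
H\"older's inequality gives
\begin{equation}\label{hold}
\int_{t_0}^T\frac{\|w\|_{L^\infty}}t\,dt\le CM^{1/4}\Big(\int_{t_0}^T\|w_x\|^2dt\Big)^{1/4}\Big(\int_{t_0}^\infty t^{-4/3}dt\Big)^{3/4}\le C(ME_0)^{1/2}.
\end{equation}
Therefore
\begin{equation}\label{rho}
\int_{t_0}^T\rho\,dt\le C\big((ME_0)^{1/2}+E_0+\chi M+(MQ)^{1/2}\big).
\end{equation}
For $j<m$ consider
\[
\mathcal I(t)=\iint_{x<x'}z_m^2(x,t)\,z_j^2(x',t)\,dx\,dx',\qquad 0\le\mathcal I\le C\chi^2M .
\]
Its derivative is $\int a\,\partial_t(z_j^2)+\int\tilde a\,\partial_t(z_m^2)$, where $a=\int_{-\infty}^xz_m^2$ and $\tilde a=\int_x^\infty z_j^2$ are bounded by $C\chi^2$. By \eqref{zsq} and Lemma \ref{L32},
\begin{align*}
\mathcal I'+\int(\lambda_m-\lambda_j)z_j^2z_m^2\,dx\le{}& C\chi^2\Big(\int_I|w|^2dy+\|w_x\|^2+\rho\Big)\\
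&+C\int|z_jz_m|\,|w|\big(|w_x|+|w|^2+t^{-1}|w|\big)dx .
\end{align*}
Since $\||w|^3\|\le C\|w\|^2\|w_x\|$, the last integral is at most $C\chi\|z_jz_m\|(\|w_x\|+t^{-1}\|w\|)$. Integrating in time and summing over $j<m$, we find
\[
Q\le C\chi^2\Big(M+\int_{t_0}^T\rho\,dt\Big)+C\chi(MQ)^{1/2}.
\]
With \eqref{rho} and Young's inequality this gives $Q\le C\chi^2(M+E_0)$. The second claim then follows from \eqref{rho}.
\end{proof}

We can now derive an energy identity for each field. A \emph{weight} is a nonnegative Lipschitz function $a(y)$ whose derivative has compact support.

\begin{lemma}\label{L34}
For every $j$, every fixed weight $a$ and $t\in[t_0,T]$,
\begin{equation}\label{bal}
\begin{aligned}
\int az_j^2(t)\,dx+\int_{t_0}^t\!\!\int(a\lambda_j'-a'c_j)z_j^2\,dy\,ds&+2\int_{t_0}^t\!\!\int a\beta_j(l_j\cdot w_x)^2dx\,ds\\
&=2\sum_m\int_{t_0}^t\!\!\int a\,\Omega_{jm}c_mz_jz_m\,dy\,ds+X,
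\end{aligned}
\end{equation}
where $X$ is negligible.
\end{lemma}

\begin{proof}
Multiply \eqref{zsq} by $a$ and integrate. Since $|a_x|\le C/t$, Lemmas \ref{L32} and \ref{L33} and \eqref{errs} give \eqref{bal} with $a\beta_j(l_j\cdot w_x)^2$ replaced by $w_x\cdot Pw_x$. Here $P(y)$ is the symmetric matrix with $\xi\cdot P\xi=a(l_j\cdot\xi)(l_j\cdot B(U)\xi)$. Let $K(y)$ be given by \eqref{comp}, with $A=A(U)$. The difference between the two integrands is $w_x\cdot KAw_x$, so we must show that its integral is negligible.

Since $|K_x|+|K_t|\le C/t$ and $K$ is skew,
\begin{align*}
\frac d{dt}\int w\cdot Ku_x&=\int\big(w_t\cdot Ku_x-w_x\cdot Ku_t\big)+O\Big(\frac1t\int|w|(|u_x|+|u_t|)\Big)\\
&=-\int\big((2w_x+\ub_x)\cdot Kw_t+w_x\cdot K\ub_t\big)+O\big(\rho+\|h_x\|^2\big).
\end{align*}
Insert $w_t=-A(\ub)w_x+h_x+O(|w||u_x|)$. We apply \eqref{BV} with $\psi=w$ to the terms $\ub_x\cdot KAw_x$ and $w_x\cdot K\ub_t$, and with $\psi=h$ to the term $\ub_x\cdot Kh_x$. This gives
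\[
\frac d{dt}\int w\cdot Ku_x=2\int w_x\cdot KAw_x+O\big(\rho+\|h_x\|^2+\|w_x\|\|h_x\|+t^{-1}\|u_x\|_{L^\infty}\big).
\]
The time integral of the remainder is negligible by Lemmas \ref{L31} and \ref{L33}. For its last term, use the argument of \eqref{hold} with $u_x$ in place of $w$. Finally, $|\int w\cdot Ku_x|\le CM^{1/2}\|u_x\|$ is negligible by Lemma \ref{L31}.
\end{proof}

Two choices of weight will be needed. First take $a=\min\{1,(|y|-L+1)_+\}$. Then $a\Omega=0$ and $a\lambda_j'=0$, while $-a'c_j\ge c$ for $L-1<|y|<L$. Hence
\begin{equation}\label{in}
\int_{t_0}^T\!\!\int_{L-1<|y|<L}|w|^2dy\,dt\quad\text{is negligible}.
\end{equation}
Next let $\Delta\subset I_k$ be an interval of length $\delta$, and let $m\ne k$. Take $a$ with values in $[0,1]$, constant on both sides of $\Delta$, and with $a'=-\delta^{-1}\operatorname{sgn}c_m$ on $\Delta$. The terms of \eqref{bal} containing $\lambda_m'$ or $\Omega$ are at most $CM$. Thus
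\begin{equation}\label{thin}
\int_{t_0}^T\!\!\int_\Delta z_m^2\,dy\,dt\le C\delta M+X_\Delta ,
\end{equation}
where $C$ does not depend on $\delta$, and $X_\Delta$ is negligible for each fixed $\Delta$.

It remains to treat the sum on the right of \eqref{bal}. This is the only place where (S) is used.

\begin{lemma}\label{L35}
For every fixed weight $a$ and all $j,m$, the integral $\int_{t_0}^t\int a\,\Omega_{jm}c_mz_jz_m\,dy\,ds$ is negligible.
\end{lemma}

\begin{proof}
\emph{Step 1.} We pass to the variables $y=x/t$ and $\tau=\ln t\in[\tau_0,\tau_1]$, and set
\[
Z_j=t^{1/2}z_j,\qquad F_j=t^{1/2}\,l_j\cdot(h-q),\qquad Y_j=c_jZ_j-F_j .
\]
At fixed $y$, equation \eqref{weq} reads $\partial_t(tw)+\partial_y\big((A(U)-y)w-h+q\big)=0$. Multiplying it by $t^{1/2}l_j$, we get
\begin{equation}\label{ZY}
\D Z_j+\partial_yY_j=(\Omega Y)_j .
\end{equation}
For $J\subset\R$, let $|\cdot|_J$ be the norm of $L^2(J\times(\tau_0,\tau_1))$. Since $dt=t\,d\tau$ and $dx=t\,dy$,
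\begin{equation}\label{Zb}
|Z|_I^2+\sup_\tau\int|Z|^2dy\le CM .
\end{equation}
Furthermore
\[
|F|_\R^2\le C\int_{t_0}^T\frac{\|w_x\|^2+\|\ub_x\|^2+\|w\|^2\|w\|_{L^\infty}^2}{t}\,dt\le C\int_{t_0}^T\rho\,dt
\]
is negligible. In particular $|Y|_I^2\le C(M+E_0)$.

\emph{Step 2.} Define the accumulated flux
\[
\Phi_j(y,\tau)=\int_{\tau_0}^\tau e^{-(\tau-s)/2}\,Y_j(y,s)\,ds ,
\]
so that $|\Phi_j|_J\le2|Y_j|_J$ for every $J$. By \eqref{ZY},
\begin{equation}\label{Phi}
\D\Phi_j=Y_j,\qquad \partial_y\Phi_j=-Z_j+(\Omega\Phi)_j+Z_j^0,\qquad Z^0:=e^{-(\tau-\tau_0)/2}Z(\cdot,\tau_0),
\end{equation}
and $|Z^0|_\R^2\le CE_0$. On $I_j$ we have $Y_j=-F_j$, so $|\Phi_j|^2_{I_j}$ is negligible. By \eqref{in}, so is $|\Phi|^2_{\{L-1<|y|<L\}}$.

Let $\zeta=\min\{1,L-|y|\}$, which equals $1$ on $I$. On $J_j$ we have $Z_j=c_j^{-1}(\D\Phi_j+F_j)$. Hence $\zeta\Phi$ satisfies \eqref{ibvp} with
\[
g_j=\zeta Z_j^0-\zeta c_j^{-1}F_j+\zeta'\Phi_j+\sum_m\Omega_{jm}\mathbf 1_{I_m}\Phi_m .
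\]
The squared norm of each term is negligible. By Lemma \ref{L23} and the inclusion $I\subset I_j\cup J_j$, it follows that $|\Phi|_I^2$ is negligible. Since $\partial_\tau|\Phi|^2\le2|\Phi||Y|$, we conclude that
\begin{equation}\label{Phis}
|\Phi|_I^2+\sup_\tau\int_I|\Phi|^2dy\quad\text{is negligible}.
\end{equation}

\emph{Step 3.} From \eqref{ZY} and \eqref{Phi} we obtain the identity
\begin{align*}
(\lambda_j-\lambda_m)Z_jZ_m={}&\partial_\tau(\Phi_jZ_m)+\partial_y(\Phi_jY_m)+F_jZ_m-F_mZ_j\\
&-\big((\Omega\Phi)_j+Z_j^0\big)Y_m-\Phi_j\big((\Omega Y)_m-Z_m\big).
\end{align*}
Let $j\ne m$, and let $b(y)$ be a Lipschitz function on $\R$ which vanishes outside $I$. Multiply the identity by $b/(\lambda_j-\lambda_m)$, and integrate over $\R\times(\tau_0,\ln t)$, by parts in the first two terms on the right. Every resulting term is the product of one of $\Phi,F,Z^0$ with one of $Z,Y$. By Step 1 and \eqref{Phis},
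\begin{equation}\label{dc}
\int_{t_0}^t\!\!\int b\,z_jz_m\,dy\,ds\quad\text{is negligible}.
\end{equation}

The coefficient $a\Omega_{jm}c_m$ vanishes if $j=m$, and it vanishes on $I_m$ and outside $I$. It is Lipschitz on each fan $I_k$, $k\ne m$, but may jump at its ends. Cut it off on the intervals of length $\delta$ at these ends, and apply \eqref{dc} to the resulting function $b$. By \eqref{thin} and the Cauchy--Schwarz inequality, the remainder is at most $C\delta^{1/2}M$ plus a negligible quantity. As $\delta$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
Use \eqref{bal} with
\[
a_j(y)=\exp\big(\Lambda\min\{\operatorname{dist}(y,I_j),2L\}\big)\ge1 .
\]
If $j\in\K$, then on $I_j$ we have $a_j\lambda_j'-a_j'c_j=1$, by the monotonicity of the wave in Lemma \ref{L21}-(2). Where $0<\operatorname{dist}(y,I_j)<2L$, this expression equals $a_j(\lambda_j'+\Lambda|c_j|)$, and further away it is zero. By Lemma \ref{L21}, for large $\Lambda$ it is nonnegative almost everywhere and at least $1$ on $J_j$. The right side of \eqref{bal} is negligible by Lemma \ref{L35}. Summing over $j$ and using \eqref{beta}, we find that $M$ is negligible.

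Choosing $\theta=\frac12$ fixes $\chi$ and gives $M\le CE_0$. The remaining terms in \eqref{est} are bounded by Lemma \ref{L31}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Choose $\delta_0$ so small that $2(C_0\delta_0)^{1/2}+\delta_0^{1/2}\le\chi/2$, where we may assume $C_0\ge1$. Then \eqref{boot} holds for $T$ close to $t_0$, and whenever it holds, Proposition \ref{P2} improves it by a factor of two. By continuity and Proposition \ref{P1}, the solution is global and satisfies \eqref{est}.

Since $\|\ub_x\|\to0$, estimate \eqref{est} gives $\liminf_{t\to\infty}\mathcal E(t)=0$. By \eqref{high}, $\mathcal E'$ is bounded above by an integrable function. Hence $\mathcal E(t)\to0$, and so $\|w_x\|\to0$. Now \eqref{conv} follows from $\|w\|_{L^\infty}^2\le C\|w\|\|w_x\|$.
\end{proof}

\section{Instability of strong rarefaction waves}\label{S4}

Let $\mu$ be an eigenvalue with $\re\mu>\frac12$, and let $Y$ be an eigenfunction. Put
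\[
\mathbf Y=\sum_jY_jr_j,\qquad W=-\mu^{-1}\mathbf Y' .
\]
By \eqref{edge}, $W$ is a nonzero, compactly supported function in $L^2$. Since $l_j\cdot\mathbf Y'=Y_j'-(\Omega Y)_j$, system \eqref{eig} says that $c_j\,l_j\cdot W=Y_j$ almost everywhere. Thus $(A(U)-y)W=\mathbf Y$, and $t^{\mu-1}W(x/t)$ is a weak solution of
\begin{equation}\label{lin}
w_t+(A(\ub)w)_x=0 .
\end{equation}
Its $L^2$ norm is $t^{\re\mu-1/2}\|W\|$. Below, $\omega$ is a fixed smooth, compactly supported probability density on $\R$.

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{T3}]
For $t\ge1$, system \eqref{lin} is symmetrizable hyperbolic with Lipschitz coefficients. For each datum in $L^2$ it has a unique weak solution in $L^\infty_{\rm loc}([1,\infty);L^2)$, which is continuous in time and depends continuously on the datum. By the construction above, the solution operators are not uniformly bounded. So there are a real $\varphi\in C_c^\infty$ with $\|\varphi\|^2\le\delta/2$ and a time $t_1>1$ at which the solution with $w(1)=\varphi$ has norm greater than $R$. Take
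\[
u_0=\omega*U(\cdot/t_0)+t_0^{-1/2}\varphi(\cdot/t_0).
\]
The mollification changes $U(\cdot/t_0)$ by $O(t_0^{-1/2})$ in $L^2$, and $E_0\to\|\varphi\|^2$ as $t_0\to\infty$.

Let $\kappa$ be smaller than the distance from the range of $U$ to $\partial\mathcal O$. Suppose that, for a sequence $t_0\to\infty$, there are global solutions with $\|w\|\le R$ and $\|w\|_{L^\infty}\le\kappa$. The relative entropy $\eta(u|\ub)=\eta(u)-\eta(\ub)-\eta'(\ub)w$ is then comparable to $|w|^2$, and
\begin{align*}
\frac d{dt}\int\eta(u|\ub)\,dx&=-\int u_x\cdot\eta''(u)h\,dx+\int\ub_x\cdot\eta''(\ub)(h-q)\,dx\\
&\le-c\|h\|^2+C(1+R^2)t^{-1}.
\end{align*}
So $\int_{t_0}^{2t_1t_0}\|h\|^2dt$ is bounded along the sequence. The rescaled functions $\hat w(x,t)=t_0^{1/2}w(t_0x,t_0t)$ satisfy $\|\hat w(t)\|\le R$ and $\hat w(1)\to\varphi$ in $L^2$. By \eqref{weq},
\[
\hat w_t+(A(\ub)\hat w)_x=\partial_x\big[t_0^{1/2}(h-q)(t_0x,t_0t)\big].
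\]
On $\R\times(1,2t_1)$, the part of the bracket containing $h$ is $O(t_0^{-1/2})$ in $L^2$, and the part containing $q$ is $O(t_0^{-1/2})$ in $L^1$. A weak-star limit of $\hat w$ therefore solves \eqref{lin} with datum $\varphi$, and has norm at most $R$ on $[1,2t_1]$. This contradicts the choice of $\varphi$ and $t_1$.
\end{proof}

\subsection{An unstable wave}

\begin{proof}[Proof of Theorem \ref{T4}]
\emph{Step 1.} Write $u=(v,p)\in\R\times\R^2$. As in \cite{Yo,Je}, we let the eigenvectors of the outer families depend on a Burgers variable. Put
\[
\mathbf e_1(v)=(-\sin v,\cos v),\qquad \mathbf e_3(v)=(\cos v,\sin v),\qquad p_j=\mathbf e_j(v)\cdot p .
\]
For $b>0$, take $B=\Id$ and $f=\nabla\Psi$, where
\[
\Psi(v,p)=\frac{v^3+p_1^3+p_3^3}{6}+\frac{(v-b)p_1^2+(v+b)p_3^2}{2}.
\]
Then (A1) and (A2) hold with $\eta=|u|^2/2$. On the line $p=0$ the eigenvalues of $A$ are $v-b$, $v$, $v+b$, with orthonormal eigenvectors
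\[
r_1=(0,\mathbf e_1),\qquad r_2=(1,0),\qquad r_3=(0,\mathbf e_3).
\]
There $\nabla\lambda_j\cdot r_j=\Psi'''(r_j,r_j,r_j)=1$, so all fields are genuinely nonlinear. Let $U$ be the $2$-rarefaction wave with $U(y)=(y,0)$ on $I_2=[0,\ell]$.

The only nonzero entries of $\Omega$ on $I_2$ are $\Omega_{31}=1$ and $\Omega_{13}=-1$. Thus $\Theta_2=\ell$, and \eqref{eig} reduces to
\[
Y_3'+\frac\mu bY_3=Y_1,\qquad Y_1'-\frac\mu bY_1=-Y_3,\qquad Y_3(0)=Y_1(\ell)=0 .
\]
For $0<\alpha<\pi/2$ this problem has the solution
\[
Y_3=\sin(y\sin\alpha),\qquad Y_1=\sin(y\sin\alpha+\alpha),\qquad \mu=b\cos\alpha,\qquad \ell=\frac{\pi-\alpha}{\sin\alpha}.
\]
Every $\ell>\pi/2$ arises in this way, and $\mu>\frac12$ for large $b$. This proves the last assertion of the theorem.

\emph{Step 2.} Fix $\alpha=\pi/6$ and $b=4$, so that $\sigma:=\mu-1=2\sqrt3-1>2.4$. Here $W=c_1^{-1}Y_1r_1+c_3^{-1}Y_3r_3$. By \eqref{edge}, $W$ is Lipschitz and $W'$ has bounded variation. Define
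\[
u^a=\ub+a(t)W(x/t),\qquad a(t)=t_0^{-11/20}(t/t_0)^\sigma,\qquad u_0=\omega*u^a(\cdot,t_0).
\]
Then $E_0\le Ct_0^{-1/10}$, and $\psi:=u-u^a$ satisfies $\|\psi(t_0)\|^2\le C/t_0$.

Let $a_*,\kappa\in(0,1)$ be small, and define $t_*$ by $a(t_*)=a_*$. The constants $C$ below do not depend on $a_*$ or $\kappa$. Suppose that $\|u-\ub\|_{L^\infty}\le\kappa$ as long as $u$ exists. Bounded solutions of this uniformly parabolic system can be continued, so $u$ exists on $[t_0,t_*]$. Since $aW$ solves \eqref{lin}, the residual
\[
G:=u^a_t+f(u^a)_x=\big(f(u^a)-f(\ub)-A(\ub)aW\big)_x
\]
satisfies $\|G\|\le Ca^2t^{-1/2}$. Because $f$ is a gradient,
\[
\frac12\frac d{dt}\|\psi\|^2+\|\psi_x\|^2=-\int u^a_x\cdot\big(f(u)-f(u^a)-A(u^a)\psi\big)-\int\psi_x\cdot u^a_x-\int\psi\cdot G .
\]
We have $u^a_x=t^{-1}\mathbf 1_{I_2}r_2+O(a/t)$. On $p=0$, the Hessian of $f_1=\Psi_v$ has eigenvalues $1$ and $1\pm2b$, the least of which is $-7$. Hence the first term on the right is at most $\frac1{2t}\big(7+C(\kappa+a_*)\big)\|\psi\|^2$. As in \eqref{BV}, the second is at most
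\[
Ct^{-1}\|\psi\|^{1/2}\|\psi_x\|^{1/2}\le\|\psi_x\|^2+\frac{\|\psi\|^2}{100\,t}+Ct^{-3/2}.
\]
The third is at most $\|\psi\|^2/(100t)+Ca^4$. For small $\kappa$ and $a_*$, the function $N(t)=\|\psi\|^2/t$ therefore satisfies
\[
N'\le\frac{6.2}{t}\,N+\frac{Ca^4}{t}+Ct^{-5/2}\qquad\text{on }[t_0,t_*].
\]

\emph{Step 3.} Since $4\sigma>6.2$, Gronwall's inequality gives
\[
N(t_*)\le Ca_*^4+Ct_0^{-3/2}(t_*/t_0)^{6.2}.
\]
We have $(t_*/t_0)^\sigma\le t_0^{11/20}$ and $\frac{6.2}{2.4}\cdot\frac{11}{20}<\frac32$. So the last term tends to zero as $t_0\to\infty$. Now take the $L^2(dy)$ norm of $a_*W=(u-\ub)-\psi$ over the support of $W$ at time $t_*$. This yields
\[
a_*\|W\|\le C\kappa+N(t_*)^{1/2}\le C\kappa+Ca_*^2+o(1).
\]
If we choose first $a_*$ and then $\kappa$ small enough, this is false for all large $t_0$. The contradiction proves the theorem.
\end{proof}

\end{document}
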